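# Minimal Riesz energy points: separation, covering, discrepancy and the second term of the energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimal Riesz $s$-energy configurations on $\mathbb S^d$ have separation and covering radius of order $N^{-1/d}$ for every $s>-2$. For $-2<s<d$ we prove the two-term expansion of the minimal energy conjectured by Kuijlaars–Saff and Brauchart–Hardin–Saff. For $s<d$, both results hold on every closed manifold with smooth positive equilibrium density. We also prove Korevaar's conjecture on the discrepancy of Fekete points on the sphere.

## 1. Results

Let $M\subset\mathbb R^p$ be a compact connected $C^\infty$ submanifold without boundary, of dimension $d\ge2$. Put $K_s(x)=|x|^{-s}/s$ for $s\neq0$ and $K_0(x)=-\log|x|$. A *minimizer* is a configuration $X=(x_1,\dots,x_N)$ attaining
$$\mathcal E_s(M,N)=\min_{X\in M^N}\sum_{i\ne j}K_s(x_i-x_j).$$

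### Previous work

**Separation and covering.** Dahlberg [Da] proved separation and covering of order $N^{-1/d}$ on hypersurfaces for $s=d-1$. Hardin, Reznikov, Saff and Volberg [HRSV] extended the separation to $d-1\le s<d$. On $\mathbb S^d$, optimal separation is known for $d-2\le s<d$ [KSS, DS, BDS], and both properties are known for $s>d$ [KS, DM, HSW]. For $s<d-2$ the maximum principle fails. In the range $0\le s<d-2$ the best separation bound was of order $N^{-1/(s+2)}$ (see [DM, MM]), and the problem is listed as open in [BKMS]. For $s=d$ the known bound was of order $(N\log N)^{-1/d}$ [KS].

**Energy.** For $-2<s<d$, the order of the second term of $\mathcal E_s$ is known on spheres and, by [BGHM], on homogeneous manifolds. The existence of its coefficient, and its value in special dimensions, were conjectured in [KS, BHS]. To my knowledge, the only case settled on a sphere with $d\geq2$ was $(d,s)=(2,0)$, with existence proved in [BS] and the value in [O1]. In flat space with a confining field, an expansion is known for $d-2\le s<d$ [PS].

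**Discrepancy.** Korevaar [Ko] conjectured that for $s=d-1$ the spherical cap discrepancy of minimizers is $O(N^{-1/d})$. Götz [Gö] proved $O(N^{-1/d}\log N)$. For other $s$ only weaker powers were known, for instance Wolff's $O(N^{-1/3})$ for $(d,s)=(2,0)$; see [MM].

### New results

We use the following hypothesis.

**(H)** $-2<s<d$, and there is a smooth probability density $\rho>0$ on $M$ whose potential $\int_MK_s(x-y)\rho(y)\,d\mathrm{vol}(y)$ equals a constant $I_s$ on $M$.

By symmetry, (H) holds for all $-2<s<d$ on $\mathbb S^d$ and on any $M$ that is an orbit of a compact group of isometries. It also holds on every hypersurface $M$ when $d-1\le s<d$, which is the setting of [HRSV]; see §4.3.

**Theorem 1.** Assume (H), or let $M=\mathbb S^d$ and $s=d$. There are $c,C>0$ such that, for large $N$, every minimizer satisfies
$$\min_{i\ne j}|x_i-x_j|\ge cN^{-1/d},\qquad \max_{y\in M}\min_i|y-x_i|\le CN^{-1/d}.$$

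With the known case $s>d$, this covers all $s>-2$ on the sphere. For $s\le-2$, minimizers can collapse onto two antipodal points.

**Theorem 2.** There are constants $C_{s,d}$, depending only on $s$ and $d$, such that under (H)
$$\mathcal E_s(M,N)=I_sN^2+C_{s,d}\Big(\int_M\rho^{1+s/d}\Big)N^{1+s/d}+o(N^{1+s/d})\qquad(s\ne0),$$
$$\mathcal E_0(M,N)=I_0N^2-\frac1dN\log N+\Big(C_{0,d}-\frac1d\int_M\rho\log\rho\Big)N+o(N).$$
If $\mathbb R^d$ contains a universally optimal lattice $\Lambda$ of covolume one, then $C_{s,d}=\zeta_\Lambda(s)/s$ and $C_{0,d}=\zeta_\Lambda'(0)$. Here $\zeta_\Lambda$ is the analytic continuation of $\sum_{v\in\Lambda\setminus0}|v|^{-s}$.

The last assertion applies for $d=8,24$ by [CKMRV], and for $d=2$ by the recent preprint [O2], which is used nowhere else. For Thomson's problem it gives
$$\mathcal E_1(\mathbb S^2,N)=N^2-(1.106\ldots)N^{3/2}+o(N^{3/2}).$$
We do not address the conjectures of [BHS] for $s\ge d$, or the conjectured value for $d=4$.

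**Theorem 3.** Let $-2<s\le d-1$. For every minimizer on $\mathbb S^d$ and every spherical cap $B$ of normalized area $|B|$,
$$\big|\#(X\cap B)-N|B|\big|\le C\,(1+N|B|)^{(d-1)/d}.$$
In particular, the cap discrepancy is $O(N^{-1/d})$. The case $s=d-1$ is Korevaar's conjecture on the sphere.

**Method.** The three theorems rest on Proposition 6. It replaces the maximum principle by a weighted energy inequality in which the background charge absorbs the $L^1$ norm of the potential. This is in the spirit of energy methods for higher-order free boundary problems [Be]. Induction on scales is familiar from local laws for Coulomb and Riesz gases [AS, PeS], which concern $s\ge d-2$ and use screening. Our estimate also applies to truncated kernels, and this makes screening unnecessary in Theorem 2.

## 2. Notation and two lemmas

We assume (H), except in §§4.2–4.3. Throughout, $N$ is large and constants depend only on $M$ and $s$. Put
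$$\beta=d-s,\qquad\lambda=N^{1/d},\qquad\Sigma=\lambda M,\qquad d\sigma=\rho(x/\lambda)\,d\mathrm{vol}_\Sigma .$$
For $X\in\Sigma^N$ let $\mu=\sum\delta_{x_i}$ and $\nu=\mu-\sigma$, so that $\nu(\Sigma)=0$. Write $B(z,r)=\{x\in\Sigma:|x-z|<r\}$. Let $\ell=\varepsilon_0\lambda$, with $\varepsilon_0>0$ small and fixed. We use $\nabla$ for derivatives on $\Sigma$ and $\partial$ for derivatives in $\mathbb R^p$.

**Bumps.** Fix $n=2d+3$. For $1\le r\le\ell$ set
$$\|F\|_{z,r}=\max_{j\le n}r^j\sup_{B(z,r)}|\nabla^jF|.$$
An *$r$-bump at $z$* is a smooth function $f$ supported in $B(z,r)$ with $\|f\|_{z,r}\le1$. Define
$$b(r)=\sup\Big\{r^{-d}\Big|\int f\,d\nu\Big|: f\text{ an }r\text{-bump}\Big\}.$$
If $\{z_m\}$ is a maximal $r/2$-separated subset of $\Sigma$, a partition of unity gives
$$\Big|\int F\,d\nu\Big|\le Cr^db(r)\sum_m\|F\|_{z_m,r}.\tag{2.1}$$
Let $g_t(x)=\exp(-|x|^2/t^2)$. By (2.1), on $\Sigma$ and for $0\le j\le n$,
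$$|\partial^j(g_t*\nu)|\le\begin{cases}Cr^{d-j}b(r),&r\le t\le2r,\\ C(\ell/t)^2\ell^{d-j}b(\ell),&t\ge\ell.\end{cases}\tag{2.2}$$
For the second line, replace $g_t$ by $g_t-1$, using $\nu(\Sigma)=0$.

**Kernels.** Put
$$k_R=\int_0^Rg_t\,\frac{dt}{t^{1+s}},\qquad D_R=\int_1^R\frac{dt}{t^{1+s}},\qquad k_\infty=\lim_{R\to\infty}(k_R-D_R)=\Gamma_sK_s-\gamma_s .$$
Here $\Gamma_s=\Gamma(1+s/2)$, $\gamma_s=1/s$ for $s\ne0$, and $\gamma_0$ is half of Euler's constant. Define
$$J_R(X)=\iint_{\ne}(k_R-D_R)(x-y)\,d\nu\,d\nu,\qquad J_\infty(X)=\iint_{\ne}k_\infty(x-y)\,d\nu\,d\nu,$$
where $\neq$ means that the $N$ self-interactions are omitted. By (H), the minimizers of $J_\infty$ are the dilated Riesz minimizers. Since Gaussians are positive definite,
$$J_{R'}-J_R=\int_R^{R'}\Big(\int g_t*\nu\,d\nu\Big)\frac{dt}{t^{1+s}}\ge0\qquad(R\le R'\le\infty).\tag{2.3}$$

For $r\ge1$ we regularize $k_r$ by
$$q_r=\int_0^rg_t\,\min(t^2,t^{-s})\frac{dt}t,\qquad e(r)=q_r(0)=\tfrac12+D_r .$$
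The difference $\kappa=k_r-q_r$ is nonnegative and independent of $r$. It has Gaussian decay and satisfies $\kappa*\sigma\le C$.

Fix $\alpha$ with $\max(0,-s)<\alpha<\min(2,\beta/2)$, which is possible because $d\ge2$. Then
$$r^{-s}\le Ce(r),\qquad e(t)\le C(t/r)^\alpha e(r)\qquad(1\le r\le t).\tag{2.4}$$

**Lemma 4 (weighted positivity).** There is a constant $A_0\ge1$ with the following property. For $r\ge1$ and $z\in\mathbb R^p$, let
$$W(x)=\big(1+|x-z|^2/(A_0r)^2\big)^{-2d}.$$
Then $\int W\,(q_r*\eta)\,d\eta\ge0$ for every compactly supported signed measure $\eta$ on $\mathbb R^p$.

*Proof.* Put $\theta(t)=t^p\min(t^2,t^{-s})$. For $t'\ge t$, the ratio $\theta(t')/\theta(t)$ lies between $(t'/t)^{p-s}$ and $(t'/t)^{p+2}$. Hence
$$\hat q_r(\xi)=\pi^{p/2}\int_0^r\theta(t)\exp(-t^2|\xi|^2/4)\frac{dt}t\asymp\theta\Big(\frac r{1+r|\xi|}\Big),$$
and the same holds with $8$ in place of $4$. It follows that
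$$|\partial^\gamma\hat q_r|\le C_\gamma r^{|\gamma|}\hat q_r,\qquad \hat q_r(\xi+\zeta)\le C(1+r|\zeta|)^{p+2}\hat q_r(\xi).\tag{2.5}$$

Write $W=P^{-2}$, where $P>0$ is a polynomial. Put $\omega=\eta/P$ and $\|\omega\|^2=(2\pi)^{-p}\int\hat q_r|\hat\omega|^2$. Expanding $P(y)$ about $x$ gives the finite sum
$$\int W(q_r*\eta)\,d\eta=\|\omega\|^2+\sum_{\gamma\ne0}\iint q_r(x-y)(y-x)^\gamma m_\gamma(x)\,d\omega(x)\,d\omega(y),$$
where $m_\gamma=\partial^\gamma P/(\gamma!P)$. By (2.5) and Cauchy–Schwarz, the term with index $\gamma$ has modulus at most $Cr^{|\gamma|}\|m_\gamma\omega\|\,\|\omega\|$.

Now $m_\gamma(x)=(A_0r)^{-|\gamma|}M_\gamma((x-z)/(A_0r))$, where $M_\gamma$ is a fixed symbol of order at most $-1$. Its Fourier transform is integrable and decays rapidly. Minkowski's inequality and the second bound in (2.5) therefore give $\|m_\gamma\omega\|\le C(A_0r)^{-|\gamma|}\|\omega\|$. So the sum has modulus at most $CA_0^{-1}\|\omega\|^2$, and we take $A_0$ large. ∎

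**Lemma 5 (inversion).** Let $f$ be an $r$-bump at $z$, with $1\le r\le\ell$. For each $R\in\{r,\infty\}$ there is a smooth function $\varphi$ on $\Sigma$ with
$$\int f\,d\nu=\int\varphi\,(k_R*\nu)\,d\sigma,\qquad|\varphi(x)|\le Cr^d(r+|x-z|)^{-d-\beta}.\tag{2.6}$$

(a) If $R=\infty$, then $\int\varphi\,d\sigma=0$. If moreover $|\nabla^jf|\le C_jr^{-j}$ for all $j$, then $|\nabla^j\varphi|\le C_j'r^d(r+|x-z|)^{-d-\beta-j}$.

(b) There is $\varphi_1$ with $k_r*(\varphi_1\sigma)=1$ on $\Sigma$, $|\varphi_1|\le Cr^{-\beta}$, and $\int\varphi_1\,d\sigma\ge cr^{-\beta}N$.

*Proof.* Rescale to $M$ and put $h=r/\lambda\le\varepsilon_0$. Let $T_h$ be the operator on $L^2(M)$ with kernel $k_h$. In a small chart, the squared Euclidean distance equals $(x-y)^\top G(x,y)(x-y)$, with $G$ smooth and positive definite. The kernel is therefore
$$h^\beta(2\pi)^{-d}\int\exp(i(x-y)\cdot\xi)\,\mathsf a(x,y,h\xi)\,d\xi,$$
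where
$$\mathsf a(x,y,\xi)=\frac{\pi^{d/2}}{\sqrt{\det G}}\int_0^1t^{\beta-1}\exp(-t^2\xi^\top G^{-1}\xi/4)\,dt .$$
This amplitude is a symbol of order $-\beta$, and $\mathsf a\asymp(1+|\xi|)^{-\beta}$. Away from the diagonal the kernel and its derivatives are $O(h^\infty)$. Thus $h^{-\beta}T_h$ is an elliptic semiclassical pseudodifferential operator. For small $\varepsilon_0$ it is invertible, with inverse of order $\beta$ in the same calculus [Zw, Ch. 14].

For $R=\infty$, let $T$ have kernel $K_s+1-I_s$, so that $T\rho=1$. This kernel differs from $k_1/\Gamma_s$ by a smooth one, so $T$ is elliptic of order $-\beta$. For $\phi=t\rho+\phi_0$ with $\int\phi_0=0$, we have $\langle T\phi,\phi\rangle=t^2+\langle T\phi_0,\phi_0\rangle$. By the Gaussian representation this is positive unless $\phi=0$. Hence $T$ is invertible, and its inverse is pseudodifferential of order $\beta$ [Sh, §8].

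In both cases the inverse has local symbols bounded by $C(h^{-1}+|\xi|)^\beta$, and its kernel is bounded off the diagonal by $C|x-y|^{-d-\beta}$. In a chart, $|\hat f(\xi)|\le Ch^d(1+h|\xi|)^{-n}$, and $n>d+\beta$. So the inverse applied to $f$ is $O(h^{-\beta})$ everywhere, and $O(h^d|x-z|^{-d-\beta})$ when $|x-z|\ge2h$. The same argument bounds the derivatives in (a).

For $R=\infty$, subtract $(\int T^{-1}f)\rho=(\int f\rho)\rho=O(h^d)$. This makes the integral zero and changes the potential by a constant, which $\nu$ annihilates.

For (b), the symbol bound gives $|T_h^{-1}1|\le Ch^{-\beta}$. Positivity gives $\int T_h^{-1}1\ge \mathrm{vol}(M)/\|T_h\|\ge ch^{-\beta}$.

Dividing by $\rho$ (and by $\Gamma_s$ if $R=\infty$) and scaling back proves the lemma. ∎

## 3. The estimate at all scales

**Proposition 6.** Let $1\le r\le\ell$ and $R\in\{r,\infty\}$. Every minimizer of $J_R$ on $\Sigma^N$ satisfies
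$$b(r)\le Ce(r)r^{-\beta}.$$

*Proof.* Put
$$u=k_R*\nu,\qquad k^r=k_R-k_r,\qquad H=k^r*\nu,\qquad V=H+q_r*\nu=u-\kappa*\nu .$$

**Step 1: the basic inequality.** Let $u_i=k_R*(\nu-\delta_{x_i})$. Moving the single point $x_i$ shows that $u_i(x_i)\le u_i(y)$ for all $y\in\Sigma$. Since $\kappa\ge0$ and $k_r\ge0$,
$$u_i(x_i)\ge V(x_i)-k^r(0)-e(r)-C,\qquad u_i(y)\le u(y)-k^r(y-x_i).$$
If $R=r$, then $k^r=0$. If $R=\infty$, then $k^r(0)-k^r(x)\le Cr^{-s-2}|x|^2$.

Fix $z\in\Sigma$. With $C$ large, set $\Psi=Ce(r)$ if $R=r$, and $\Psi(x)=Ce(r)(1+|x-z|^2/r^2)$ if $R=\infty$. Then $V(x_i)-\Psi(x_i)\le u(y)+\Psi(y)$ for all $i$ and $y$. So $c_*=\inf_\Sigma(u+\Psi)$ satisfies
$$V-c_*\le\Psi\ \text{ on }X,\qquad u-c_*\ge-\Psi\ \text{ on }\Sigma .$$
The second inequality implies $V-c_*\ge|u-c_*|-2\Psi-\kappa*\mu$.

Let $W$ be the weight of Lemma 4. Since $\kappa*(W\sigma)\le CW$, we obtain
$$\int W(V-c_*)\,d\nu\le C\int W\Psi\,d(\mu+\sigma)-\int W|u-c_*|\,d\sigma .$$
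By Lemma 4 we may drop $q_r*\nu$ from $V$ on the left. Thus
$$\int W|u-c_*|\,d\sigma\le C\int W\Psi\,d(\mu+\sigma)-\int W(H-c_*)\,d\nu.\tag{3.1}$$
The same inequality holds with $W\equiv1$.

**Step 2: the case $R=r$.** Here $H=0$, and $c_*$ does not depend on $z$. Average $u_i(x_i)\le u(y)$ against $\sigma/N$. Since $k_r*\sigma\le Cr^\beta$, this gives $\sum_{j\ne i}k_r(x_i-x_j)\le Cr^\beta$. As $k_r(x)\ge cr^{-s}$ for $|x|\le 2r$, every ball of radius $r$ contains at most $Cr^d$ points.

With $W\equiv1$, (3.1) gives $\int|u-c_*|\,d\sigma\le Ce(r)N$. Also $\int\varphi_1u\,d\sigma=\nu(\Sigma)=0$, so Lemma 5(b) yields $|c_*|\le Ce(r)$. The weighted form of (3.1) now gives
$$\int_{B(z,r)}|u|\,d\sigma\le Ce(r)r^d\quad\text{for every }z.$$
The conclusion follows from (2.6).

**Step 3: consequences of an oscillation bound.** From now on $R=\infty$. Define
$$a(t)=\sup_z\inf_{c'\in\mathbb R}t^{-d}\int_{B(z,t)}|u-c'|\,d\sigma .$$
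Suppose that $a(t)\le Ae(t)$ for all $t\ge r$. We claim that, with $C$ independent of $A$,
$$b(t)\le CAe(t)t^{-\beta}\qquad(r\le t\le\ell),\tag{3.2}$$
$$\|H-c'\|_{w,r}\le Cr^{-d}\int_{B(w,r)}|u-c'|\,d\sigma+CAe(r)\qquad(w\in\Sigma,\ c'\in\mathbb R).\tag{3.3}$$

For (3.2), let $\bar u$ be the mean of $u$ on $B(z,t)$. By (2.4) and telescoping, the mean of $|u-\bar u|$ on $B(z,2^kt)$ is at most $CA2^{k\alpha}e(t)$. By Lemma 5(a), we may replace $u$ by $u-\bar u$ in (2.6). Summing over dyadic annuli proves (3.2), because $\alpha<\beta$.

For (3.3), insert (3.2) into (2.2) and integrate over $t\geq r$. For $1\le j\le n$ this gives
$$|\partial^jH|\le CA\Big(\int_r^\ell e(t)t^{-j-1}dt+e(\ell)\ell^{-j}\Big)\quad\text{on }\Sigma.$$
Since $\alpha<2$, the right side is at most $CAe(r)r^{-j}$ for $j\ge2$, and at most $CA\ell e(r)r^{-2}$ for $j=1$.

The $j$-th derivatives of a normal chart of $\Sigma$ are $O(\lambda^{1-j})$. So in normal coordinates at $w$, the derivatives of $H$ of order $2\le j\le n$ are $O(Ae(r)r^{-j})$. Hence there is a function $P$, affine in these coordinates, with
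$$\|H-c'-P\|_{w,r}\le CAe(r).$$
Choose an $r$-bump $f$ at $w$ with $\|P\|_{w,r}\le Cr^{-d}|\int fP\,d\sigma|$; a normalized cutoff of $P$ will do. We have
$$\int f(H-c')\,d\sigma=\int f(u-c')\,d\sigma-\int k_r*(f\sigma)\,d\nu .\tag{3.4}$$

For $t\le r$,
$$\|g_t*(f\sigma)\|_{x,r}\le Ct^d\exp(-c|x-w|^2/r^2).$$
Near the support of $f$, this follows by substituting $y=x+tv$ in a chart before differentiating. Away from the support, differentiate the Gaussian directly. By (2.1), the last integral in (3.4) therefore has modulus at most $Cr^{d+\beta}b(r)\le CAe(r)r^d$. This proves (3.3).

**Step 4: induction on scales.** Apply (3.1) with $r=\ell$ and $W\equiv1$. Since $\int(H-c_*)\,d\nu\ge0$ by (2.3), we get $\int|u-c_*|\,d\sigma\le Ce(\ell)N$. Hence $a(t)\le C_0e(t)$ for $t\ge\ell$.

Let $A\ge1$ and $r\le\ell$, and suppose that $a(t)\le Ae(t)$ for $t\ge2r$. Since $a(t)\le2^da(2t)$, Step 3 applies with $CA$ in place of $A$. Put
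$$\varepsilon=Ae(r)r^{-\beta}\le CAr^{\alpha-\beta}.$$
Then $b(r)\le C\varepsilon$. If $\varepsilon\le1$, every ball of radius $r$ contains at most $Cr^d$ points, so the first term on the right of (3.1) is at most $Ce(r)r^d$. Estimate the second term by (2.1) and (3.3). The result is
$$\int W|u-c_*|\,d\sigma\le Ce(r)r^d+C\varepsilon\int W|u-c_*|\,d\sigma+C\varepsilon Ae(r)r^d .$$
For $r\ge r_0(A)$ we have $C\varepsilon A\le\frac12$. Then $a(r)\le C_1e(r)$, with $C_1$ independent of $A$.

Take $A=\max(1,C_0,C_1)$. Downward induction gives $a(r)\le Ae(r)$ for all $r\ge r_0(A)$. For $1\le r\le r_0$ we have $a(r)\le r_0^da(r_0)$. Thus
$$a(r)\le Ce(r)\qquad(r\ge1),\tag{3.5}$$
and (3.2) completes the proof. ∎

## 4. Proof of Theorem 1

### 4.1. Under hypothesis (H)

Let $X$ minimize $J_\infty$. If $B(z,r)$ contains no point of $X$, a nonnegative bump shows that $b(r)\ge c$. Since $b(r)\le Cr^{\alpha-\beta}$, this forces $r\le C$, which is the covering bound.

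For separation, use Proposition 6, (3.3) and (3.5) at $r=1$. Unit balls contain boundedly many points, and $H$ has bounded first and second derivatives. So does $k_1*\sigma$, by the chart computation in Step 3. The kernel $k_1$ has Gaussian decay, and $k_1-\Gamma_sK_s$ is smooth. Therefore, on $B(x_i,1)$,
$$u_i=\text{const}+F+\Gamma_s\sum_{j\ne i,\ |x_j-x_i|<2}K_s(\cdot-x_j),\qquad\|F\|_{C^2}\le C .$$
The sum has boundedly many terms, and $u_i$ is minimal at $x_i$.

If $s\ge0$, compare $u_i(x_i)$ with the mean of $u_i$ on $B(x_i,1)$. The sum at $x_i$ is then at most $C$. Each term is bounded below, so $|x_i-x_j|\ge c$.

If $s<0$, no $x_j$ with $j\neq i$ equals $x_i$. Otherwise the mean of $u_i-u_i(x_i)$ over a small geodesic sphere of radius $\delta$ would be at most $-c\delta^{|s|}+O(\delta^2)<0$. For $x\ne x_j$,
$$\Delta_\Sigma K_s(x-x_j)\le-(d-2-s)|x-x_j|^{-s-2}+C\lambda^{-1}|x-x_j|^{-s-1},$$
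and $d-2-s>0$. Since $\Delta_\Sigma u_i(x_i)\ge0$, we get $|x_i-x_j|^{-s-2}\le C$. Scaling back to $M$ finishes the proof. ∎

### 4.2. The case $s=d$ on the sphere

We adapt Dahlberg's method [Da] to codimension two. Work on the unit sphere with $h=N^{-1/d}$, and put
$$U(y)=\sum_j|y-x_j|^{-d},\qquad v(x,t)=\sum_j(|x-x_j|^2+t^2)^{-d/2},$$
$$m(x,t)=-t\partial_tv=d\sum_jt^2(|x-x_j|^2+t^2)^{-d/2-1}.$$
A bar denotes the average over rotations of $\mathbb S^d$. Note that $\bar m(t)\asymp N$ for $0<t\le1$.

Both $U$ and $\bar U$ are harmonic in $\mathbb R^{d+2}\setminus\mathbb S^d$. At $y=(\varrho x,y')$, with $x\in\mathbb S^d$,
$$|y-x_j|^2=\varrho(|x-x_j|^2+t^2),\qquad t^2=\big((1-\varrho)^2+y'^2\big)/\varrho .$$
So $U/\bar U=v/\bar v$. This ratio obeys the maximum principle, tends to $1$ at infinity, and has mean $1$ for each $t$. Its minimum and maximum over $t\ge h$ are therefore attained at points $(x^-,h)$ and $(x^+,h)$. The sign of the $t$-derivative at these points gives
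$$m(x^-,h)\le CN,\qquad m(x^+,h)\ge cN .$$

*Separation.* By the first bound, $B(x^-,2h)$ contains boundedly many points. Choose $y\in B(x^-,h)$ at distance at least $ch$ from $X$. Then
$$U(y)-v(y,h)\le Cm(y,h)\le CN.$$
The gradient of $v(\cdot,h)$ vanishes at $x^-$, and its Hessian is $O(N/h^2)$ on $B(x^-,h)$. Hence $v(y,h)\le v(x^-,h)+CN$. By minimality, for every $i$,
$$\sum_{j\ne i}|x_i-x_j|^{-d}\le U(y)\le v(x^-,h)+CN\le v(x_i,h)+CN.\tag{4.1}$$
Thus the nonnegative terms $|x_i-x_j|^{-d}-(|x_i-x_j|^2+h^2)^{-d/2}$, $j\neq i$, have sum at most $CN$. It follows that $|x_i-x_j|\ge ch$.

*Covering.* Let $\delta(x)=\operatorname{dist}(x,X)$. Separation gives $|\nabla v(\cdot,h)|\le CN/h$, and
$$m(x,t)\le CNt^2/\delta(x)^2\quad\text{when }\delta(x)\ge h.$$
Hence $x^+$ lies within $Ch$ of some $x_i$. By (4.1), $v(x^+,h)\le v(x^-,h)+CN$. The maximum principle then gives $|v-\bar v|\le CN$ for all $t\ge h$.

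If $h\le t\le\min(1,\delta(x))$, we conclude that
$$cN\log(t/h)\le\bar v(h)-\bar v(t)\le CN+\int_h^tm(x,\tau)\frac{d\tau}\tau\le CN .$$
Thus $\delta(x)\le Ch$. ∎

### 4.3. Hypersurfaces satisfy (H) for $d-1\le s<d$

The equilibrium potential $U$ equals $I_s$ on $M$ and is at most $I_s$ in $\mathbb R^{d+1}$ [HRSV, Theorems 4.1 and 4.2]. By the ellipticity shown in Lemma 5, the equilibrium measure has a smooth density $\rho\ge0$.

Suppose that $\rho(x_0)=0$. Then $\rho(y)=O(|y-x_0|^2)$, so $U$ is differentiable along the normal line at $x_0$. Its derivative vanishes, since $x_0$ is a maximum. On the other hand, $I_s-U$ is nonnegative and is annihilated off $M$ by $(-\Delta)^{(d+1-s)/2}$. The Poisson formula in an exterior tangent ball gives $I_s-U\ge ct^{(d+1-s)/2}\ge ct$ at small normal distance $t$. This is a contradiction.

## 5. Proof of Theorem 2

**Step 1: truncation.** Let $X$ minimize $J_R$, with $1\le R\le\ell$. Take $R'\in[R,2R]$, or $R'=\infty$ if $R=\ell$. By (2.1)–(2.4) and Proposition 6,
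$$J_{R'}(X)-J_R(X)\le CNR^\beta b(R)^2\le CNR^{2\alpha-\beta}.$$
Thus $\min J_{R'}\le\min J_R+CNR^{2\alpha-\beta}$. Since $2\alpha<\beta$, summing over dyadic scales gives
$$\min J_\infty\le\min J_R+CNR^{2\alpha-\beta}.\tag{5.1}$$
It remains to study the short-range problem with $R$ fixed.

**Step 2: the constant.** For a periodic set $\mathcal C\subset\mathbb R^d$ of density one, let $\Theta_{\mathcal C}(t)$ be the average over $x\in\mathcal C$ of $\sum_{y\in\mathcal C}g_t(x-y)$. Define
$$\mathsf P(R)=\inf_{\mathcal C}\int_0^R(\Theta_{\mathcal C}(t)-1)\frac{dt}{t^{1+s}},\qquad \mathsf J(R)=\mathsf P(R)-\frac{\pi^{d/2}R^\beta}\beta+D_R .$$
By Poisson summation, $\Theta_{\mathcal C}(t)-\pi^{d/2}t^d$ is nonnegative and decays rapidly as $t\to\infty$. So $\mathsf J$ is nondecreasing and bounded above. Define $C_{s,d}$ by
$$\lim_{R\to\infty}\mathsf J(R)=\Gamma_sC_{s,d}+\gamma_s .$$

A universally optimal lattice $\Lambda$ minimizes $\Theta_{\mathcal C}(t)$ for every $t$. In that case the limit equals
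$$\int_0^1(\Theta_\Lambda-1-\pi^{d/2}t^d)\frac{dt}{t^{1+s}}+\int_1^\infty(\Theta_\Lambda-\pi^{d/2}t^d)\frac{dt}{t^{1+s}}=\frac{\Gamma_s\zeta_\Lambda(s)+1}s,$$
by the usual continuation formula for $\zeta_\Lambda$. At $s=0$ the right side is $\zeta_\Lambda'(0)+\gamma_0$. This gives the stated values of $C_{s,d}$.

**Step 3: the short-range limit.** By scaling, the infimum of the $k_R$-energy per point over periodic sets of density $\varrho$ is
$$\Xi_R(\varrho)=\varrho^{s/d}\,\mathsf P(R\varrho^{1/d}).$$
It is nondecreasing in $\varrho$, because $k_R$ is radially decreasing. In particular, $\mathsf P$ has at most countably many discontinuities. By Fubini's theorem, for almost every $R$ the function $\Xi_R$ is continuous at $\rho(x)$ for almost every $x\in M$. Fix such an $R\geq1$.

Call a sequence of configurations *equidistributed* if $\mu/N$, scaled back to $M$, converges weakly to $\rho\,\mathrm{vol}$. We claim that every such sequence of distinct points satisfies
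$$\liminf\frac1N\sum_{i\ne j}k_R(x_i-x_j)\ge\int_M\rho\,\Xi_R(\rho),\tag{5.2}$$
and that for some such sequence the left side is a limit and equality holds.

Cover all but $\varepsilon$ of the volume of $M$ by finitely many disjoint closed sets $Q$. Choose each to have diameter at most $\varepsilon$ and to be a smooth $(1+\varepsilon)$-bi-Lipschitz image of a cube.

For the lower bound, discard all pairs that do not lie in a common $\lambda Q$. Pull the points of $\lambda Q$ back to its cube and dilate by $1+\varepsilon$. This does not increase their energy. Repeat them periodically, with gaps of $\varepsilon$ times the side length. The interaction between copies tends to zero, by Gaussian decay. So the energy per point in $\lambda Q$ is at least $\Xi_R((1-C\varepsilon)\inf_Q\rho)-o(1)$. Letting $N\to\infty$ and then $\varepsilon\to0$ proves (5.2).

For the upper bound, take a periodic set of density $\inf_Q\rho$ whose energy per point is within $\varepsilon$ of the infimum. Dilate it by $1+\varepsilon$, restrict it to the cube, and map it to $\lambda Q$. Together these pieces contain $(1+O(\varepsilon))N$ points, and the interaction between different pieces tends to zero. Delete any excess points. Add any missing ones independently with law $\sigma/N$, at expected cost $O_R(\varepsilon N)$. A diagonal sequence with $\varepsilon\to0$ proves the claim.

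**Step 4: conclusion.** Uniformly on $M$, we have $k_R*\sigma(\lambda x)\to\pi^{d/2}R^\beta\rho(x)/\beta$. Put $\tau=\rho^{1/d}$, and note that $D_R=\tau^s(D_{R\tau}-D_\tau)$. By Step 3, the least limiting value of $J_R/N$ along equidistributed sequences is
$$S(R)=\int_M\rho\,\tau^s\big(\mathsf J(R\tau)-D_\tau\big).$$
Minimizers of $J_\infty$ are equidistributed, because $b(\ell)\to0$. So (2.3) and (5.1) give
$$S(R)\le\liminf\frac{\min J_\infty}N\le\limsup\frac{\min J_\infty}N\le S(R)+CR^{2\alpha-\beta}.$$
Letting $R\to\infty$, we obtain
$$\lim\frac{\min J_\infty}N-\gamma_s=\begin{cases}\Gamma_sC_{s,d}\int\rho^{1+s/d},&s\ne0,\\ C_{0,d}-\frac1d\int\rho\log\rho,&s=0.\end{cases}$$
Finally, $\min J_\infty-\gamma_sN$ equals $\Gamma_sN^{-s/d}(\mathcal E_s-I_sN^2)$ for $s\ne0$, and $\mathcal E_0-I_0N^2+\frac1dN\log N$ for $s=0$. ∎

## 6. Proof of Theorem 3

Now $\Sigma$ is a sphere and $X$ minimizes $J_\infty$. Caps of radius at most $1$ are handled by separation. By taking complements, it suffices to treat caps $\Omega$ of radius $T\ge1$ that lie in a hemisphere.

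A Whitney decomposition writes $1_\Omega$ as a sum of $O((T/t)^{d-1})$ bounded multiples of $t$-bumps for each dyadic $1\le t\le\min(T,\ell)$, plus a bounded function supported within distance $C$ of $\partial\Omega$. Hence
$$|\nu(\Omega)|\le CT^{d-1}\Big(1+\sum_{t\text{ dyadic}}t\,b(t)\Big).\tag{6.1}$$
For $s<d-1$, Proposition 6 gives $tb(t)\le Ct^{s+1-d}e(t)$. The sum is then bounded, which proves the theorem in this range.

For the rest of the section let $s=d-1$ and $K(x)=|x|^{-s}$. We know that $b(t)\le C/t$, and we need to gain a power of $t$. Call a function or vector field *$r$-regular* if it is supported in a ball of radius $Cr$ and its $j$-th derivatives are bounded by $C_jr^{-j}$ for all $j\geq 0$.

**Lemma 7.** If $1\le r\le\ell$, $f$ is $r$-regular and $\int f\,d\sigma=0$, then
$$\Big|\int f\,(K*\nu)\,d\sigma\Big|\le Cr^{d-1/4}.$$

This lemma implies the theorem. Indeed, the bumps in the Whitney decomposition can be taken regular. For a regular $r$-bump $f$, take $\varphi$ from Lemma 5(a). Cut $\varphi$ into dyadic annuli and correct the integrals of the pieces by a telescoping sum. Since $\int\varphi\,d\sigma=0$, this gives
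$$\varphi=\sum_{k\ge0}r^d(2^kr)^{-d-1}f_k,$$
where $f_k$ is $2^kr$-regular with mean zero and the sum stops at scale $\ell$. By Lemma 7, $|\int f\,d\nu|\le Cr^{d-5/4}$. So $tb(t)$ may be replaced by $Ct^{-1/4}$ in (6.1), and the sum is again bounded.

*Proof of Lemma 7.* We show that a minimizer has almost constant energy density and almost no shear stress. The balance of forces then makes its potential almost constant.

By (3.5) we may assume that $r$ is large. Put $L=r^{2/3}$, and let $\tilde O$ denote a bound up to a power of $\log r$. Write
$$G[\eta,\eta']=\iint_{x\ne y}G(x,y)\,d\eta(x)\,d\eta'(y),\qquad G[\eta]=G[\eta,\eta],$$
and let $\nu_\Omega$ be the restriction of $\nu$ to $\Omega$.

**Step 1: cells and kernels.** An *admissible map* is a $\sigma$-preserving, uniformly bi-Lipschitz map $\Phi:B(w,2L)\to\Sigma$ with $|\nabla^j\Phi|\le C_jL^{1-j}$ for $j\geq1$. A *cell* is a set $\Phi(B(w,L))$.

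Call a signed measure *tame* if it has two properties:

- it is the sum of a bounded density and of masses $\pm1$ at uniformly separated points;
- it integrates every $t$-bump with $1\le t\le L$ to $\tilde O(t^{d-1})$.

By the Whitney argument above, $\nu_\Omega$ and $\nu-\nu_\Omega$ are tame for every cell $\Omega$. So are rotations of $\nu_\Omega$ and admissible images of $\nu_{B(w,L)}$. We call these last two kinds of measures *transplants*.

Call $G$ *standard* if $|\nabla_x^i\nabla_y^jG|\le C|x-y|^{-s-i-j}$ for $i,j\le n$ and $|x-y|\le Cr$. Use smooth cutoffs in $|x-y|$ to write $G=\sum_{t=1,2,4,\dots}G_t$. Here $G_1$ is supported in $|x-y|\le2$, and each other $G_t$ in $|x-y|\asymp t$. Put $G^\flat=\sum_{t\le C_*L}G_t$, with $C_*$ so large that $G^\flat=G$ on $\Omega\times\Omega$ for every cell $\Omega$.

Take two tame measures whose atoms together form a separated set, and let $t\le C_*L$. Applying the bump bound in each variable, each ball of radius $t$ contributes
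$$\tilde O(t^{-s}t^{2(d-1)})=\tilde O(t^{d-1})$$
to their $G_t$-interaction. For $t=1$ this follows from separation instead. A cell is covered by $O((L/t)^d)$ such balls, and the $Ct$-neighbourhood of its boundary by $O((L/t)^{d-1})$. So for a tame $\eta$ carried by a cell $\Omega$,
$$G[\eta]=\tilde O(L^d),\qquad G^\flat[\eta,\nu-\nu_\Omega]=\tilde O(L^{d-1}).\tag{6.2}$$
The second bound requires the atoms of $\eta$ to be separated from $X\setminus\Omega$.

**Step 2: local minimality.** We claim that a transplant $\eta=\mu_Y-\sigma|_\Omega$ satisfies
$$K[\nu_\Omega]\le K[\eta]+\tilde O(L^{d-1}).\tag{6.3}$$

First delete the points of $Y$ within distance $1$ of $\partial\Omega$. By tameness, the number of remaining points differs from $\#(X\cap\Omega)$ by some $m=\tilde O(L^{d-1})$. Correct this by adding or deleting $m$ interior points, at mutual distances at least $c(L^d/m)^{1/d}$. By Theorem 1 this can be done while keeping the configuration separated.

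These changes affect $\tilde O(t^{d-1})$ points in any ball of radius $1\le t\le L$, so the new measure $\eta'$ is tame. At each affected point, the potentials of $\eta$ and $\eta'$, without the self-term, are $\tilde O(1)$, because each dyadic scale contributes $\tilde O(t^{-s}t^{d-1})$. Hence $K[\eta']=K[\eta]+\tilde O(L^{d-1})$.

The measure $\nu-\nu_\Omega+\eta'$ comes from an $N$-point configuration. By minimality,
$$K[\nu_\Omega]\le K[\eta']+2K[\eta'-\nu_\Omega,\nu-\nu_\Omega].$$
The $K^\flat$ part of the last term is $\tilde O(L^{d-1})$, by (6.2). The rest equals
$$2\int(K-K^\flat)*\nu\;d(\eta'-\nu_\Omega).$$
Since $b(t)\le C/t$, the integrand has $j$-th derivatives $O(L^{-j})$ for $1\le j\le n$. The measure has total mass zero and is a difference of tame measures on $\Omega$. So this part is also $\tilde O(L^{d-1})$, which proves (6.3).

**Step 3: constant energy density.** Applying (6.3) in both directions gives $K[\nu_\Omega]=K[\nu_{g\Omega}]+\tilde O(L^{d-1})$ for every rotation $g$. By (6.2), $K[\nu_{g\Omega}]=K^\flat[\nu_{g\Omega},\nu]+\tilde O(L^{d-1})$. Averaging over $g$, we obtain, for every cell,
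$$K[\nu_\Omega]=\bar e\,\sigma(\Omega)+\tilde O(L^{d-1}),\qquad\bar e=K^\flat[\nu]/N.\tag{6.4}$$

**Step 4: small shear stress.** For a vector field $\psi$, put
$$G_\psi(x,y)=(\psi(x)-\psi(y))\cdot\partial K(x-y).$$
Let $B=B(w,L)$. Let $\psi_0$ be tangent and divergence-free on $B(w,3L)$, with $|\nabla^j\psi_0|\le C_jL^{1-j}$ for $j\ge0$. Its flow $\Phi_\tau$ is admissible for $|\tau|\le c$.

Set $\phi(\tau)=K[(\Phi_\tau)_*\nu_B]$. By (6.3) and (6.4),
$$\phi(\tau)\ge\phi(0)-\tilde O(L^{d-1}).$$
The second $\tau$-derivative of $K(\Phi_\tau x-\Phi_\tau y)$ is a standard kernel on $B(w,2L)^2$. So $\phi''=\tilde O(L^d)$, by (6.2). Taking $\tau=\pm L^{-1/2}$ gives
$$G_{\psi_0}[\nu_B]=\phi'(0)=\tilde O(L^{d-1/2}).\tag{6.5}$$

**Step 5: the local stress.** Since $f$ has mean zero, $f=\operatorname{div}\psi$ for a tangent field $\psi$ such that $\psi/r$ is $r$-regular. This follows from the compactly supported Poincaré lemma in a chart. When $r\asymp\lambda$, take $\psi=\nabla\Delta^{-1}f$ instead.

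On $B(w,3L)$, split $\psi=Z+\psi_1+\psi_0$. Here $Z$ is the rotation field of least angular speed with $Z(w)=\psi(w)$, so $G_Z=0$. In normal coordinates at $w$, with volume density $\mathsf j$, set
$$\psi_1(x)=\frac x{\mathsf j(x)}\int_0^1(\mathsf jf)(\tau x)\,\tau^{d-1}d\tau .$$
Then $\operatorname{div}\psi_1=f$, and the remainder $\psi_0$ satisfies the hypotheses of Step 4.

As a map into $\mathbb R^{d+1}$, the field $\psi_1$ differs from $f(w)(x-w)/d$ by a map whose $j$-th derivatives are $O((L/r)L^{1-j})$. By homogeneity of $K$, the kernel $G_{\psi_1}+\frac sdf(w)K$ is $L/r$ times a standard kernel. Combining (6.2), (6.4) and (6.5),
$$\frac{G_\psi^\flat[\nu_{B(w,L)},\nu]}{\sigma(B(w,L))}=-\frac sd\,\bar e\,f(w)+\tilde O\big(L^{-1/2}+L/r\big).$$
The left side and $f(w)$ both vanish outside a ball of radius $Cr$. Integrate in $d\sigma(w)$. The left side gives $G_\psi^\flat[\nu]$, and the main term on the right gives zero. Thus
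$$G_\psi^\flat[\nu]=\tilde O(r^{d-1/3}).$$

Each remaining piece $(G_\psi)_t[\nu]$ is $O(r^d/t)$. For $t\le Cr$, there are $O((r/t)^d)$ relevant balls, each contributing $O(t^{d-1})$. For larger $t$, the kernel has size $rt^{-s-1}$ and is a bump at scale $r$ in one variable and at scale $t$ in the other. It therefore contributes $O(rt^{-s-1}r^{d-1}t^{d-1})=O(r^d/t)$. Summing over $t>C_*L$, we get
$$G_\psi[\nu]=\tilde O(r^{d-1/3}).\tag{6.6}$$

**Step 6: balance of forces.** Since $X$ is a critical point of the energy, $G_\psi[\mu]=0$. The potential $K*\sigma$ is constant on $\Sigma$. Differentiating $\int K(\Phi_\tau x-\Phi_\tau y)\,d\sigma(y)$ along the flow of $\psi$ therefore gives
$$\int G_\psi(x,y)\,d\sigma(y)=-K*(f\sigma)(x).$$
In particular $G_\psi[\sigma]=0$, and
$$G_\psi[\nu]=-2G_\psi[\mu,\sigma]=2\int f\,(K*\nu)\,d\sigma .$$
Together with (6.6), this proves Lemma 7 and hence Theorem 3. ∎
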